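\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,parskip,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\cO}{\mathcal O}\newcommand{\sO}{\mathscr O}
\newcommand{\cK}{\mathcal K}\newcommand{\cS}{\mathcal S}\newcommand{\cG}{\mathcal G}
\newcommand{\bT}{\mathbf T}\newcommand{\bV}{\mathbf V}
\newcommand{\sJ}{\mathsf J}\newcommand{\sW}{\mathsf W}\newcommand{\sI}{\mathsf I}
\newcommand{\fM}{\mathfrak M}\newcommand{\fP}{\mathfrak P}
\newcommand{\fp}{\mathfrak p}\newcommand{\fn}{\mathfrak n}\newcommand{\fa}{\mathfrak a}
\newcommand{\hot}{\mathbin{\widehat\otimes}}\newcommand{\Lot}{\otimes^{\mathbf L}}
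\newcommand{\ov}{\overline}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\Ig}{Ig}
\title{On Breuil's Lattice Conjecture for $\GL_2$ in Arbitrary Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Breuil's lattice conjecture for $\GL_2(K)$ in the completed cohomology of unitary Shimura curves, for all regular Hodge--Tate weights and all inertial types. The field $K$ may be ramified and the level need not be minimal. We assume that $p>\max(2,[K:\Q_p])$, that the global residual representation is absolutely irreducible, and that the semisimplified local residual representation is not a twist of $1\oplus\omega$. We show that the entire $\GL_2(K)$-stable lattice in the locally algebraic representation depends only on the local Galois representation.

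The proof combines a multiplicity one theorem for a locally defined representation of the mirabolic subgroup with a computation of the twisted Jacquet modules of completed cohomology, based on the Igusa stack.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Breuil's lattice conjecture}

Let $K/\Q_p$ be finite of degree $d$. The $p$-adic Langlands program seeks to attach a unitary Banach representation of $\GL_2(K)$ to a two-dimensional representation of $G_K$. For $K=\Q_p$ this was achieved by Colmez \cite{Col}, and Emerton found these representations in the cohomology of modular curves \cite{Eme11}. For general $K$, completed cohomology supplies candidates, and one wants to know that they are independent of the global data. The lattice conjecture asks this for their locally algebraic vectors.

Let $F$ be a CM field and $w\mid p$ a split place with $F_w=K$. Let $r\colon G_F\to\GL_2(\cO)$ occur in the cohomology of a unitary Shimura curve, with $\ov r$ absolutely irreducible. We regard $r_w=r|_{G_K}$ as a representation over $\cO$. Let $H$ be the integral completed cohomology localized at $\ov r$, with the Galois representation factored out. The $r$-eigenspace of $H[1/p]$ contains a locally algebraic representation $\Pi=\pi\otimes V_\lambda$ determined by $r_w$. In turn, $\Pi$ contains the locally algebraic type $\sigma(\lambda,\tau)$ of $\GL_2(\cO_K)$. Intersecting with $H$ produces lattices in $\Pi$ and in $\sigma(\lambda,\tau)$.

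Breuil \cite{Bre} conjectured that the second lattice is local when $r_w$ is tamely potentially Barsotti--Tate. Emerton, Gee and Savitt \cite{EGS} proved this for $K$ unramified and $\ov r_w$ generic. Chan \cite{Cha} extended their theorem, for definite unitary groups, to Hodge--Tate gaps at most $n$. That theorem requires $K$ unramified, $\tau$ tame and $(5n+1)$-generic, $\ov r_w$ to be $(4n+1)$-generic, and minimal level. In particular it needs $n<p/10$. Both proofs use patching and rely on $\sigma(\lambda,\tau)$ being residually multiplicity free, which fails for large weights and for deeply ramified types.

\begin{theorem}[Theorem \ref{main}]\label{intro}
Assume that $p>\max(2,d)$ and that $\ov r_w^{\,\mathrm{ss}}$ is not a twist of $1\oplus\omega$. There is a $\GL_2(K)$-stable lattice $L(r_w)\subset\Pi$, defined up to homothety in terms of $r_w$ alone, such that every embedding of $\Pi$ in the $r$-eigenspace of $H[1/p]$ induces a lattice homothetic to $L(r_w)$. In particular, the lattice induced on $\sigma(\lambda,\tau)$ depends only on $r_w$.
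\end{theorem}

The weights are unbounded, the type may be wild, and $r_w$ need not be potentially crystalline. The representation $\ov r_w$ need not be generic and may be split. No Taylor--Wiles hypothesis is imposed beyond the irreducibility of $\ov r$. It follows that the closure of $\Pi$ in completed cohomology is also local, as a unitary Banach representation.

The theorem has two limitations besides its stated hypotheses. It concerns Shimura curves, as Breuil's conjecture does, and we do not treat the definite groups of \cite{Cha}. Also, our description of $L(r_w)$ is cohomological, whereas \cite{EGS,Cha} give closed formulas in their ranges.

\subsection{Local result}

Let $P\subset\GL_2(K)$ be the mirabolic subgroup and $R$ the framed deformation ring of $\ov r_w$. From the $d$-fold exterior tensor power of the universal deformation we build an $R[P]$-module $\cK^{\cG}$. Let $\fp\subset R$ correspond to $r_w$, and let $\Pi_c\subset\Pi$ be the subspace of compactly supported Kirillov functions.

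\begin{theorem}[Theorem \ref{unique}]
The space $\Hom_P(\Pi_c,\cK^{\cG}[\fp][1/p])$ has dimension at most one.
\end{theorem}

A generator of this space defines $L(r_w)$. For $d=1$, the construction is modelled on Colmez's module $\widetilde D/\widetilde D^+$ and his Kirillov theory \cite{Col}. The spaces we use for $d>1$ were introduced by Fargues \cite{Far} and applied to $\GL_2(K)$ in \cite{BHHMS}. The closest precedent is \cite{BHHKMSS}, where a very similar module is proposed, modulo $p$ and for $K=\Q_{p^2}$, as a model for cohomology.

\subsection{Geometric result}

Characters of the unipotent subgroup of $P$ with values in perfectoid rings correspond to sections of $\sO(d)$ on the Fargues--Fontaine curve. The twisted Jacquet modules of $H$ therefore form a sheaf $\sJ$ on the space of divisors of degree $d$.

\begin{theorem}[Theorem \ref{structure}]
After a base extension, and in the sense of almost mathematics, $\sJ$ is the $d$-th symmetric power of the universal local Galois representation, tensored with a constant multiplicity module.
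\end{theorem}

This gives enough maps $H\to\cK^{\cG}$ to recover the lattice. The model for the argument is the recursion between Whittaker coefficients in Drinfeld's work \cite{Dri}. We obtain that recursion from the Igusa stacks of Daniels, van Hoften, Kim and Zhang \cite{DHKZ}, using the action of universal covers on Igusa varieties found by Caraiani and Scholze \cite{CS}. To allow $\ov r_w$ to have non-scalar endomorphisms, we use the congruences with deeply ramified forms of Scholze \cite[\S7]{Sch18} and Emerton--Pa\v sk\=unas \cite{EP}.

\subsection{Notation}

Throughout, $p$ is odd and $\omega$ is the mod $p$ cyclotomic character. Let $\varpi_K$ be a uniformizer of $K$, let $\F_q$ be its residue field, and put $\F=\ov\F_q$. The coefficient field $E$ is a sufficiently large finite extension of $W(\F)[1/p]$, with integers $\cO$ and uniformizer $\varpi$. Extending scalars to such a field does not affect the comparison of lattices. A bar denotes reduction modulo $\varpi$.

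Put $G=\GL_2(K)$ and $P=\left(\begin{smallmatrix}1&*\\0&*\end{smallmatrix}\right)$, with unipotent radical $N\cong K$. We identify $c\in K^\times$ with $\mathrm{diag}(1,c^{-1})$, which conjugates $n\in N$ to $cn$. Set
\[N_j=p^{-j}\cO_K,\qquad \Lambda_j=\cO[[N_j]],\qquad\Lambda=\Lambda_0,\qquad\Lambda_\infty=\textstyle\bigcup_j\Lambda_j.\]
Let $\mathfrak j=(Y_1,\dots,Y_d)$ and $I$ be the augmentation ideals of $\Lambda$ and $\Lambda_\infty$. A $\Lambda_\infty$-module is \emph{negligible} if a power of $I$ kills it. As $N$ is $p$-divisible, $I=I^2$ modulo $\varpi^k$. So $N$ acts trivially on a negligible module killed by $\varpi^k$.

\section{Local results}

\subsection{Notation and background}

We refer to \cite{FF}, \cite{Far} and \cite[Chapter II]{FS} for this subsection. All perfectoid spaces are over $\F$. Let $X_S$ be the Fargues--Fontaine curve of $K$ over $S$, and $B(m)$ the sheaf $S\mapsto H^0(X_S,\sO(m))$. Put $\A^+=W(\sO^+)\otimes_{W(\F)}\cO$, and define $\A$ likewise from $\sO$.

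Fix an isomorphism of $\sO(d)$ with the pullback of $\sO(1)$ from the curve of $\Q_p$, and let $\Tr$ be the trace to that curve. Define $e\colon B(d)\to1+\sO^{\circ\circ}$ by $\log[e(x)]=\Tr x$, and put $\psi_x(n)=[e(nx)]$. This identifies $Z=B(d)\smallsetminus\{0\}$ with the analytic locus of $\Spa\F[[Y_1^{1/p^\infty},\dots,Y_d^{1/p^\infty}]]$. Over $Z$, the universal character $\psi$ makes $\A^+$ a $\Lambda_\infty$-algebra.

Let $C$ be the completed algebraic closure of $\breve K$. The Weil group $W_K$ acts $\F$-linearly on $C^\flat$, and $\Div^1=\Spa C^\flat/W_K$. Let $t\in B(1)(C^\flat)$ be a non-zero section vanishing at $C$, and define $\chi\colon W_K\to K^\times$ by $g(t)=\chi(g)t$. On inertia, $\chi$ is the Lubin--Tate character. Put $W'=\ker\chi$. Then
\[B(1)\smallsetminus\{0\}=\Spa L,\qquad L=(C^\flat)^{W'}=\F((T^{1/p^\infty})).\]
Fix $\Phi\in W_K$ with $\chi(\Phi)=\varpi_K$, so that $\Phi(T)=T^q$. A \emph{leg} over $S$ is a map $y\colon S\to\Spa C^\flat$. It gives a section $t_y$ and a divisor, also denoted $y$.

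The group $\Sigma=W_K^d\rtimes S_d$ acts on $\widetilde Z=(\Spa C^\flat)^d$. The map $\widetilde Z\to Z$, $(y_i)\mapsto\prod t_{y_i}$, is equivariant for the product homomorphism $\chi\colon\Sigma\to K^\times$. Put
\[\Gamma=\{(\varpi_K^{n_i}):\textstyle\sum n_i=0\},\qquad \cS=(\Spa L)^d/\Gamma,\qquad \cG=\ker\bigl((K^\times)^d\rtimes S_d\to K^\times\bigr)/\Gamma.\]
The space $\cS$ is quasi-compact and quasi-separated, and $\cG$ is compact. The map $\cS\to Z$ is surjective and quasi-pro-\'etale, and its geometric fibres are the $\cG$-orbits.

Fix $\ov\rho\colon G_K\to\GL_2(\F)$. Let $R$ be the maximal $\cO$-flat quotient of its framed deformation ring and $\rho$ the universal representation. Tensor powers of $\rho$ are taken over $R$, and $\rho^{\otimes m}$ is a representation of $W_K^m\rtimes S_m$.

\subsection{A representation of the mirabolic subgroup}

Let $C_1,\dots,C_m$ be perfectoid fields over $\F$ with valuations $v_i$, and put $\fP=\mathbb R_{>0}^m/\mathbb R_{>0}$. Let $\varrho\colon\prod\Spa C_i\to\fP$ send a point whose rank one valuation restricts to $\ell_iv_i$ on $C_i$ to $(\ell_i)$. A compact rational polytope $\Delta\subset\fP$ defines an affinoid perfectoid open $U_\Delta$.

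Let $V_i$ be an $\F$-local system of finite rank on $\Spa C_i$, and put $V=\boxtimes V_i$ and $D_i=H^0(V_i\otimes\sO)$. Write $D_i^\circ$ and $D_i^{\circ\circ}$ for the elements of valuation $\geq0$ and $>0$. By almost acyclicity on the $U_\Delta$, the sheaf $\mathcal Q=\varrho_*(V\otimes\sO)/\varrho_*(V\otimes\sO^\circ)$ agrees with $R\varrho_*(V\otimes\sO/\sO^+)$ up to almost zero stalks.

\begin{lemma}\label{compact}
The complex $R\Gamma_c(\fP,\mathcal Q)$ is concentrated in degree $m-1$, where it equals
$\bigotimes_\F(D_i/D_i^{\circ\circ})\big/\bigotimes_\F(D_i^\circ/D_i^{\circ\circ})$.
\end{lemma}

\begin{proof}
The space $\bigotimes_\F D_i$ is dense in the sections over $U_\Delta$, so $\mathcal Q$ is a quotient of the corresponding constant sheaf. The supremum norm on $\varrho^{-1}(\ell)$ is the tensor product norm. Indeed, after trivializing the $V_i$ by finite extensions, the latter is compatible with Frobenius and hence power-multiplicative.

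A finite-dimensional $\F$-subspace of $D_i$ has an orthogonal basis. The image in $\mathcal Q$ of a tensor product of such subspaces is therefore a direct sum indexed by tensors of basis vectors. A tensor with valuations $a=(a_i)$ contributes the constant sheaf on the closure of $\{\ell:\sum a_i\ell_i<0\}$. This set is empty if all $a_i\geq0$. It is $\fP\cong\mathbb R^{m-1}$ if all $a_i\leq0$ and $a\neq0$. Otherwise it is homeomorphic to a closed half-space and has no compactly supported cohomology. Pass to the colimit over the subspaces.
\end{proof}

Let $C_c(N)=\Lambda_\infty\otimes_\Lambda C(N_0,\cO)$ be the module of compactly supported continuous functions. Let $M$ be a discrete $R$-module killed by $\varpi^k$. Then $V=\rho^{\otimes d}\otimes_RM$ defines an equivariant \'etale sheaf on $\cS$, and we put
\[K(V)=C_c(N)\Lot_{\Lambda_\infty}R\Gamma(\cS,V\hot\A^+).\]
Here and below we use v-cohomology. Modulo $\varpi^k$ we have $C(N_0,\cO)\cong R\Gamma_{\mathfrak j}(\Lambda)[d]$, and locally on $\cS$ the ideal $\mathfrak j\A^+$ has the same radical as a pseudo-uniformizer. Hence, as complexes of $\Lambda_\infty$-modules,
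\begin{equation}\label{KV}
K(V)\cong R\Gamma_{\mathfrak j}R\Gamma(\cS,V\hot\A^+)[d]\cong R\Gamma(\cS,V\otimes\A/\A^+)[d-1].
\end{equation}
In particular $K(V)$ commutes with filtered colimits in $M$.

\begin{proposition}\label{vanishing}
For $i<0$, the module $H^iK(V)$ is negligible. Hence $H^0K(V)$ is left exact in $M$, up to negligible modules.
\end{proposition}

\begin{proof}
By d\'evissage we may take $V=\ov\rho^{\boxtimes d}$. Apply Lemma \ref{compact} with $C_i=L$ and $D_i=D=(\ov\rho\otimes C^\flat)^{W'}$, and let $Q$ be the resulting module. The group $\Gamma$ acts freely and cocompactly on $\fP$. By \eqref{KV}, $H^iK(V)$ is therefore $H_{-i}(\Gamma,Q)$ up to negligible modules.

The function $\psi(n)-1\in\F[[T_1^{1/p^\infty},\dots,T_d^{1/p^\infty}]]$ is $\Gamma$-invariant and has no constant term. All its monomials have all exponents positive, since any other non-constant monomial has infinitely many $\Gamma$-translates of bounded degree. So the surjection $Q\to(D/D^\circ)^{\otimes d}$ has negligible kernel.

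As $\Phi$ multiplies valuations by $q$, the module $D/D^\circ$ is torsion free, hence flat, over $\F[\Phi^{\pm1}]$. Thus $(D/D^\circ)^{\otimes d}$ is flat over $\F[\Z^d]$ and over $\F[\Gamma]$, and has no higher homology.
\end{proof}

\begin{definition}
Put $R^*=\Hom^{\mathrm{cont}}_\cO(R,\cO)$ and $\bV=\rho^{\otimes d}\otimes_RR^*$. Define
\[\mathbf K=R\varprojlim_kK(\bV/\varpi^k),\qquad\cK=H^0(\mathbf K).\]
\end{definition}

The group $N\rtimes\Sigma$ acts $R$-linearly on $\cK$, and $P$ acts on $\cK^\cG$. By Proposition \ref{vanishing}, the negative cohomology of $\mathbf K$ and the torsion of $\cK$ are negligible.

\subsection{Multiplicity one}

Let $\pi$ be an infinite-dimensional absolutely irreducible smooth representation of $G$ over $E$. Let $V_\lambda=\bigotimes_{\tau\colon K\to E}(\Sym^{k_\tau}\otimes\det^{b_\tau})^\tau$. Put $\Pi=\pi\otimes V_\lambda$ and $\Pi_c=\pi(N)\otimes V_\lambda$. Here $\pi(N)$ is the kernel of the map to the Jacquet module. It is the irreducible $P$-representation $C_c^\infty(K^\times)$ of the Kirillov model.

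\begin{theorem}\label{unique}
Let $\fp$ be the kernel of an $\cO$-algebra map $R\to\cO$. Suppose that $\rho_\fp=\rho/\fp$ is Hodge--Tate, and that for every $\tau$ its two $\tau$-weights differ by $k_\tau+1$. Then $\dim_E\Hom_P(\Pi_c,\cK^\cG[\fp][1/p])\leq1$.
\end{theorem}

\begin{proof}
\emph{Step 1: the locus where $\psi$ is smooth.}
Let $\mathcal Y$ be the locus $p[T]\neq0$ in $\Spa\A^+(C^\flat)$. Each $\tau$ defines a map $\mathcal Y\to X_{C^\flat}$, along which $t$ pulls back to a function $t_\tau$ with simple zeros. These zeros are the spaces $\Spa C_{\breve\tau}$, with $C_{\breve\tau}=C\otimes_{\breve K,\breve\tau}E$. Here $\breve\tau\colon\breve K\to E$ extends $\tau$ and induces an integral power of Frobenius on $\F$. All these spaces are pairwise disjoint. The group $W_K$ permutes those above a given $\tau$ transitively, with stabilizer $I_K$.

The analogue of $\mathcal Y$ for $\widetilde Z$ is the sousperfectoid space $\mathcal Y^d$, where the product is over $E$. On it we have, with units $c_\tau$,
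\[\log\psi(n)=\sum_\tau\tau(n)\,c_\tau\prod_{i=1}^dt_{i,\tau}.\]
So the common zero locus of the $\log\psi(n)$ is a disjoint union of spaces $Z_m$. They are indexed by the tuples $m=(\breve\tau_1,\dots,\breve\tau_d)$ with distinct restrictions to $K$, and $\sO(Z_m)=\widehat\bigotimes_EC_{\breve\tau_i}$.

Let $n_1,\dots,n_d$ be a basis of $N_0$. Near $Z_m$, the functions $\log\psi(n_j)$ differ by an invertible matrix from equations of the $d$ factors. By the K\"unneth formula, their Koszul complex resolves $\sO(Z_m)$.

On $Z_m$ the character $\psi$ is smooth and non-trivial. The locus where it is trivial on a given fractional ideal is cut out by an $I_K^d$-invariant idempotent, so is empty or everything. Let $\mathcal M$ be the set of $m$ for which $\psi$ is trivial on $\varpi_KN_0$ but not on $N_0$. It is a single orbit of $\Sigma^0=\chi^{-1}(\cO_K^\times)\subset\Sigma$, with stabilizer $I_K^d$.

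\emph{Step 2: a local computation.}
Let $\theta\neq1$ be a character of $N_0/\varpi_KN_0$. Let $\Delta$ be a polytope whose boundary misses the points of $\fP$ below the $Z_m$, $m\in\mathcal M$. Put $A=\A^+(U_\Delta)$, where $U_\Delta\subset\widetilde Z$. We claim that
\begin{equation}\label{koszul}
\theta\Lot_\Lambda A[1/p]\cong\bigoplus_{m\in\mathcal M\text{ above }\Delta}\sO(Z_m)_\theta,
\end{equation}
where the subscript denotes the direct factor on which $\psi|_{N_0}=\theta$.

The left side is the Koszul complex of the elements $f_j=\psi(n_j)-\theta(n_j)$. Put $u=[T_1]$, and let $\mathbb B$ be the ring of functions on the affinoid $0\neq|u|^b\leq|p|\leq|u|^a$ of $\Spa A$. Since $A$ is topologically free over $\cO[[u]]$, Laurent expansion in $u$ gives
\[\mathbb B/A[1/p]\cong\mathbb B_a/\mathbb B_{\leq a}\ \oplus\ \mathbb B_b/\mathbb B_{\geq b}[1/p].\]
Here $\mathbb B_a$ and $\mathbb B_b$ are the rings of the two boundary circles, while $\mathbb B_{\leq a}$ and $\mathbb B_{\geq b}$ are those of $|u|^a\leq|p|\neq0$ and $|p|\leq|u|^b\neq0$.

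For $a$ small, $\psi(n_j)$ is close to $1$ in $\mathbb B_{\leq a}$, so some $f_j$ is a unit there. The $f_j$ generate the unit ideal of $A[1/u]/\varpi$, hence also of $\mathbb B_{\geq b}$ for $b$ large. We may therefore replace $A[1/p]$ by $\mathbb B$. Near their common zeros, $f_j$ and $\log\psi(n_j)$ differ by a unit. So \eqref{koszul} follows from Step 1 and the acyclicity of $\sO$ on $\Spa\mathbb B\subset\mathcal Y^d$.

\emph{Step 3: eigenvectors of $N_0$.}
The cone of \eqref{koszul}, formed with lattices, is a rationally acyclic complex of $p$-complete torsion free modules. By the open mapping theorem, a power of $p$ kills its cohomology. Hence \eqref{koszul} survives completed tensor product with the modules of continuous cochains of $(W')^d$ with values in $\bV$.

Cover $\fP/\Gamma$ by finitely many small polytopes as in Step 2. Up to negligible modules, $\mathbf D=R\Gamma(\cS,\bV\hot\A^+)$ is computed by the \v Cech complex of this cover with values in such cochains. The functors $\theta\Lot_\Lambda-$ and $R\Hom_\Lambda(\theta,-)$ kill negligible modules after inverting $p$. Moreover $R\Hom_\Lambda(\theta,\mathbf K)=\theta\Lot_\Lambda\mathbf D$. So the $\theta$-eigenspace of $\cK[1/p]$ is $H^0(\theta\Lot_\Lambda\mathbf D)[1/p]$.

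By \eqref{koszul}, this is $H^0$ of a complex in non-negative degrees whose first term is a sum of spaces $\bV\hot\sO(Z_m)_\theta$. Restriction to the $Z_m$ is therefore an $R[\Sigma^0]$-linear injection
\begin{equation}\label{inject}
\bigoplus_{\theta\neq1}\cK[1/p]^{N_0=\theta}\hookrightarrow\prod_{m\in\mathcal M}\bV\hot\sO(Z_m).
\end{equation}

\emph{Step 4: weights.}
The representation $\Pi_c$ has a $P$-stable filtration with graded pieces $\pi(N)\otimes\mu$. The characters $\mu=\prod\tau^{\mu_\tau}$ of $K^\times$ occurring here are distinct, and $\mu_\tau$ ranges over $k_\tau+1$ consecutive integers.

The Kirillov function $\mathbf 1_{\varpi_K^{-1}\cO_K^\times}$ is $\cO_K^\times$-invariant and lies in the sum of the $\theta$-eigenspaces with $\theta\neq1$. A $P$-map $\pi(N)\otimes\mu\to\cK^\cG[\fp][1/p]$ is determined by its value on this vector. Note that $\bV[\fp]=\rho_\fp^{\otimes d}$. By \eqref{inject} and the transitivity of $\Sigma^0$, this value is determined by one component, which lies in
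\[\bigotimes_{i=1}^d\bigl(\rho_\fp\otimes(\mu\circ\chi)^{-1}\otimes C_{\breve\tau_i}\bigr)^{I_K}.\]
By Tate's theorem \cite{Tat}, the $i$-th factor has dimension one if $\mu_{\tau_i}$ is a $\tau_i$-weight of $\rho_\fp$, and is zero otherwise. The two weights differ by $k_{\tau_i}+1$, and every $\tau$ occurs among the $\tau_i$. So at most one $\mu$ contributes, and it contributes at most one dimension.
\end{proof}

\begin{definition}\label{lattice}
In this situation, let $\kappa$ span $\Hom_P(\Pi_c,\cK^\cG[\fp][1/p])$. Since $N$ acts unipotently on $\Pi/\Pi_c$, there is a least $s\geq0$ with $I^s\Pi\subset\Pi_c$. Put
\[L(\rho_\fp)=\{v\in\Pi:\ \kappa(hgv)\in\cK/\mathrm{torsion}\ \text{ for all }h\in I^s,\ g\in G\}.\]
\end{definition}

This $G$-stable $\cO$-submodule depends, up to homothety, only on $\rho_\fp$ and $\Pi$. Theorem \ref{main} will show that it is a lattice in the cases of global origin considered there.

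\section{Completed cohomology}

\subsection{Global setup}\label{setup}

Let $F/F^+$ be a CM extension with $F^+\neq\Q$. Consider the unitary group of a hermitian plane over $F$ which has signature $(1,1)$ at one real place and is definite at the others. Its Shimura curves $\Sh_U$ are projective over $F$. Let $w\mid p$ be split over $F^+$, with $F_w=K$.

Fix a sufficiently small level $U^w$ away from $w$, and a $U^w$-stable lattice $\mathbb W$ in an algebraic representation of the factors at the other places above $p$. Let $\mathfrak m$ be a maximal ideal of the unramified Hecke algebra whose Galois representation $\ov r$ is absolutely irreducible. Put
\[\widetilde H=\varprojlim_k\varinjlim_{U_w}H^1(\Sh_{U^wU_w,\ov F},\mathbb W/\varpi^k)_{\mathfrak m},\]
and let $\mathbb T$ be the completed Hecke algebra acting on it. We use the following standard facts; see \cite{Eme06}, \cite[\S5]{Sch18}, \cite[Appendix D]{Liu} and \cite{Car}.

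\begin{enumerate}
\item[(G1)] The localized cohomology vanishes outside degree one. There is a lift $r_{\mathbb T}$ of $\ov r$ over $\mathbb T$ and a $\mathbb T[G]$-module $H$ with $\widetilde H=r_{\mathbb T}\otimes_{\mathbb T}H$.
\item[(G2)] As a representation of $\GL_2(\cO_K)$, $H$ is a direct summand of a finite power of $C(\GL_2(\cO_K),\cO)$.
\item[(G3)] After extending scalars, the locally algebraic vectors of $H[1/p]$ are a direct sum of Hecke eigenspaces. The one attached to $r$ is a finite sum of copies of $\Pi=\pi\otimes V_\lambda$. Here $\pi$ is infinite-dimensional and corresponds to $r_w$ under the classical local Langlands correspondence. The weight $\lambda$ is determined by the Hodge--Tate weights of $r_w$, whose gaps are $k_\tau+1$.
\end{enumerate}

We take $\ov\rho=\ov r_w$. A choice of basis gives a map $R\to\mathbb T$, and $\widetilde H=\rho\otimes_RH$ as a representation of $W_K$.

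We also need the fibre product formula \cite[Theorem I]{DHKZ}, including its compatibility with Frobenius \cite[Definition 5.4]{Kim}. After we impose level structure at the other places above $p$, where the Hodge cocharacter is trivial, it reads as follows.

\begin{enumerate}
\item[(G4)] There is a v-stack $\mathcal I$ over $\F$, with Hecke correspondences, whose points $a\in\mathcal I(S)$ carry a bundle $\mathcal E_a$ of rank $2$ and degree $1$ on $X_S$. For a leg $y$ over $S$, the base change $\Sh_y$ of $\varprojlim_{U_w}\Sh_{U^wU_w,C}$ along $y$ classifies triples $(a,s_1,s_2)$ with $s_i\in H^0(\mathcal E_a)$ and $\operatorname{div}(s_1\wedge s_2)=y$. The group $G$ acts on the row $(s_1,s_2)$. This description depends only on the divisor $y$, and the resulting action of $W_K$ on cohomology is the Galois action.
\end{enumerate}

The local system $\mathbb W$ is pulled back from $\mathcal I$. We omit it, and the localization at $\mathfrak m$, from the notation for cohomology.

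\subsection{Period maps}

Put $\bT=\Hom_N(C_c(N),H)$, which equals $\Hom_{N_j}(C(N_j,\cO),H)$ for every $j$. By (G2), $H|_{N_j}$ is a completed direct sum of copies of $C(N_j,\cO)$. Hence $\bT$ is a completed free $\Lambda_j$-module. It is thus flat over $\Lambda_\infty$, and evaluation gives a $P$-equivariant isomorphism
\begin{equation}\label{counit}
C_c(N)\Lot_{\Lambda_\infty}\bT/\varpi^k\cong H/\varpi^k.
\end{equation}

\begin{definition}
A \emph{period map} is an $R$-linear, $\Lambda_\infty$-linear and $W_K^d$-equivariant map $f\colon\bT\to H^0(\widetilde Z,\bV\hot\A^+)$, where $W_K^d$ acts on $\bT$ through $\chi$. It is \emph{symmetric} if $S_d$ fixes its image.
\end{definition}

The values of a period map descend to $\cS$. By \eqref{counit}, it induces maps $\kappa_f\colon H\to\cK$ and $\ov\kappa_f\colon\ov H\to H^0K(\ov\bV)$. If $f$ is symmetric, then $\kappa_f$ is an $R[P]$-linear map to $\cK^\cG$.

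Let $\fn_1,\fn_2\subset R$ cut out, in the generic fibre, the loci where $\rho$ is absolutely reducible, respectively where its trace is invariant under a non-trivial quadratic twist. Call an ideal of $R$ \emph{generic} if it contains a power of $p\fn_1\fn_2$. Away from these two loci, $\rho$ and $\Sym^2\rho$ are absolutely irreducible. So the following ideals are generic:
\begin{equation}\label{generic}
\operatorname{Ann}\bigl(\End_R(\rho^{\otimes m})/R[W_K^m]\bigr),\qquad\operatorname{Ann}\bigl((\Sym^2\rho)_{W'}\bigr).
\end{equation}

\begin{proposition}\label{density}
A period map killed by a generic ideal is zero.
\end{proposition}

\begin{proof}
It suffices to treat the ideals $\fn_1$ and $\fn_2$. If $f\neq0$, we divide by a power of $\varpi$ and assume $\ov f\neq0$.

We first show that $\ov\kappa_f$ has negligible image. Choose $\beta\in M_2(\cO_K)$ with regular semisimple reduction, elliptic in the case of $\fn_1$ and split in the case of $\fn_2$. Let $\delta$ generate the different of $K$. For $m\geq1$, put $U_m=1+p^mM_2(\cO_K)$ and define
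\[\alpha\colon U_m\twoheadrightarrow\Z/p^m,\qquad1+p^mX\mapsto\Tr_{K/\Q_p}(\delta^{-1}\operatorname{tr}\beta X).\]
By (G2), any vector of $\ov H$ lifts to some $h\in H^{U_m}$, and $h$ is the trace of some $h_0\in H^{\ker\alpha}$. Then $h-p^mh_0$ is another lift. It lies in the finite-dimensional space $H'\subset H[1/p]^{\ker\alpha}$ of vectors with $U_m$-average zero.

Every $\pi$ contributing to $H'$ contains a non-trivial character of $U_m/\ker\alpha$. So it contains a fundamental stratum of positive level, which is simple in the elliptic case and split otherwise. By \cite[\S14]{BH}, $\pi$ is supercuspidal in the first case. In the second, it is a principal series whose two characters have wildly ramified ratio, so it has no quadratic self-twist. By (G3) we get $\fn_iH'=H'$. Hence $\kappa_f(h-p^mh_0)$ is torsion, and the torsion of $\cK$ is negligible.

Now let $s\in\ov\bT$, and put $\ov\Lambda^{(a)}=\ov\Lambda/(Y_1^a,\dots,Y_d^a)$. We have
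\[R\Hom_{\ov\Lambda}(\ov\Lambda^{(a)},K(\ov\bV))\cong\ov\Lambda^{(a)}\Lot_{\ov\Lambda}R\Gamma(\cS,\ov\bV\hot\sO^+).\]
By Proposition \ref{vanishing}, $H^0$ of this complex maps to $H^0K(\ov\bV)$ with negligible kernel. The class of $1\otimes\ov f(s)$ maps into the image of $\ov\kappa_f$, so $I$ kills it. At any geometric point, $I\ov f(s)$ therefore vanishes modulo $(Y_1^a,\dots,Y_d^a)$. As $a$ is arbitrary, $\ov f(s)=0$, a contradiction.
\end{proof}

\section{Twisted Jacquet modules}

Fix an algebraically closed, spherically complete perfectoid field $C'$ over $\F$, with integers $\cO'$ and pseudo-uniformizer $\varpi'$. Put $\A'=\A^+(C')$. For $S$ affinoid perfectoid over $C'$, put $\A_k(S)=\A^+(S)/(\varpi^k,[\varpi']^k)$.

In this section all spaces are over $C'$. We use almost mathematics for the ideal $\fa\subset\A'$ generated by the $[\epsilon]$ with $|\epsilon|<1$. When an actual module is needed, we represent an almost module $M$ by $\fa\otimes M$. An almost map becomes an actual map after multiplication by any $[\epsilon]$. All constructions are made for every $k$, compatibly, and we usually omit $k$.

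\subsection{Preliminary lemmas}

\begin{lemma}\label{extension}
Let $M$ be an $\A_k(C')$-module and let $L'$ be $L$ or $C^\flat$. Let $U\subset(\Spa L')_{C'}$ be the preimage of the complement of finitely many $C'$-points of $\Div^1$.
\begin{enumerate}
\item[(i)] For all $m$, the following map is an almost isomorphism:
\[\varprojlim_jM\otimes_\cO\bigl(\A^+(L')/[T]^j\bigr)^{\otimes m}\longrightarrow H^0(U^m,M\otimes_{\A'}\A^+).\]
\item[(ii)] A section over $U$ fixed by $\zeta\otimes\Phi^n$, with $n>0$ and $\zeta\in\operatorname{Aut}M$, is almost constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (ii) follows from (i), since $\Phi$ contracts the maximal ideal of $\cO_{L'}$. In (i), since $M$ is arbitrary, induction reduces us to $m=1$. The source is exact in $M$ and the target is left exact, so we may assume $\varpi M=0$.

Suppose first that no points are removed. Normalize $v(T)=1$ and choose an orthogonal topological $\F$-basis $(e_i)$ of $L'$. A section over the annulus $|c_1|\leq|T|\leq|c_2|$ is almost a finite sum $\sum m_ie_i/c^{v(e_i)}$, where $c=c_2$ if $v(e_i)\geq0$ and $c=c_1$ otherwise. Letting $c_1\to0$ kills the terms with $v(e_i)<0$. As $|c_2|\to1$, the denominators of the terms with $v(e_i)<j$ come to divide any given $\epsilon$. This proves the claim.

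It remains to extend sections across the removed set $\mathcal Z$ inside a closed annulus. For every $\delta>0$, the module $\cO_{C^\flat}$ contains a completed free $\cO_L$-module with quotient killed by $T^\delta$. So we may take $L'=L$. Then $\mathcal Z$ is a union of finitely many orbits $\cO_K^\times z$ of classical points on the perfected projective line. By Mayer--Vietoris on that line, it suffices to show that a section $h$ on $\mathbb P^1\smallsetminus\mathcal Z$ vanishing at $\infty$ is almost zero. After multiplying by $\epsilon$, we may assume that $h$ vanishes on $|T|\geq c$ for some $c>1$.

Put $P_n=\prod_z\prod_{u\in(\cO_K/\varpi_K^n)^\times}(T-[u]z)$, where $[u]$ is the Lubin--Tate action of a representative. We have $|[u]z-[u']z|=|z|^{q^{v_K(u-u')}}$. At a point of $\cO_K^\times z$, each value $1,\dots,n-1$ of $v_K(u-u')$ thus contributes a factor $|z|^{(q-1)q^{n-1}}$ to $|P_n|$. So there are $\delta_n>\sup_{\mathcal Z}|P_n|$ with $\delta_n^{1/\deg P_n}\to0$.

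Work on the affinoid $|P_n|\geq\delta_n$. Writing $M$ as a filtered colimit of finitely presented modules, we may assume there that $M=\cO'/\eta$ with $\eta\mid\varpi'^k$. Lift $h$ to a function bounded by $1$, and by $|\eta|$ on $|T|\geq c$. The maximum principle, applied to $hP_n^\alpha$ with $\alpha\in\Z[1/p]$, gives
\[|h|\leq|\eta|^{\omega_n},\qquad\omega_n=\frac{\log(|P_n|/\delta_n)}{\log(c^{\deg P_n}/\delta_n)}\qquad\text{on }|T|\leq c.\]
On any quasi-compact subset of $\{|T|\leq c\}\smallsetminus\mathcal Z$ we have $\omega_n\to1$ uniformly. Hence $h$ is almost zero.
\end{proof}

Let $\mathbb G$ be the sheaf of sections of $\sO(2)$ on the Fargues--Fontaine curve of $\Q_p$.

\begin{lemma}\label{trivial}
Any linear action of $\mathbb G$ on a sheaf $M\otimes\A^+$, with $M$ an $\A_k(C')$-module, is almost trivial.
\end{lemma}

\begin{proof}
It suffices to show that every section of $M\otimes\A^+$ over $\mathbb G\smallsetminus\{0\}$ is constant, and we may assume $\varpi M=0$. Every geometric point of $\mathbb G\smallsetminus\{0\}$ is a product of two sections of $\sO(1)$. Pull back along the product map and apply Lemma \ref{extension}(i) for the field $\Q_p$. We obtain an element of the completion of $\bigcup_nM\otimes\F[[p^{-n}\Z_p^2]]$. It is invariant under $(u,u^{-1})$ for $u\in\Z_p^\times$.

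Such an element is the limit of its restrictions to the subgroups $p^{-n}\Z_p^2$, so it is determined by an invariant $M$-valued measure on $\Q_p^2$. The action on $\Q_p^2\smallsetminus\{0\}$ is free. Hence each compact open subset of it is a disjoint union of $p$ translates of a smaller one, and has measure zero. The measure is thus supported at $0$, and the section is constant.
\end{proof}

A \emph{functional} on an $\A'$-module is a linear map to $\A'$.

\begin{lemma}\label{functionals}
Let $M$ be a $\varpi$-torsion free $\A'$-module such that $\ov M$ is torsion free over $\cO'$. Then the functionals on $M$ are jointly almost injective on $\ov M/\varpi'$. If $M$ is $\varpi$-adically separated and $\ov M$ is $\varpi'$-adically separated, they are jointly injective on $M$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem over $C'$, the maps $\ov M\to\cO'$ compute the gauge seminorm of $\ov M$. Each of them lifts to $M\to\A'$. Indeed, the successive obstructions lie in $\Ext^1_{\A'}(M,\cO')=\Ext^1_{\cO'}(\ov M,\cO')$. This group vanishes because $\ov M$ is flat and $\cO'$ is linearly compact, hence pure-injective. Both statements follow.
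\end{proof}

\subsection{The Whittaker recursion}

Let $S$ be affinoid perfectoid, and let $x\in Z(S)$ have divisor $D$. Put
\begin{equation}\label{J}
\sJ(D)=\bT\otimes_{\Lambda_\infty,\psi_x}\A_k(S)=\varinjlim_j\,(H\otimes\A_k(S))^{N_j=\psi_x}.
\end{equation}
The transition maps are twisted traces, and the identification sends $s\otimes1$ to $s(\psi_x\mathbf 1_{N_j})$. The action of $K^\times\subset P$ shows that $\sJ(D)$ depends only on $D$. It is a discrete $\mathbb T$-module.

For a divisor $D'$ of degree $d+1$, let $Y_{D'}$ classify triples $(a,s_1,g)$. Here $a\in\mathcal I$, the section $s_1\in H^0(\mathcal E_a)$ vanishes nowhere, and $g$ is a section of $(\det\mathcal E_a)(d)$ with divisor $D'$. The sections $\beta\in H^0(\mathcal E_a(d))$ with $s_1\wedge\beta=g$ form a $B(d)$-torsor over $Y_{D'}$. Let $\mathcal L$ be the sheaf of $\A_k$-valued functions $\phi$ on this torsor satisfying $\phi(\beta+bs_1)=[e(b)]\phi(\beta)$. Define
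\[\sW(D')=\varinjlim_{j}H^1(Y_{D'},j_!j^*\mathcal L),\]
where $j$ runs over the inclusions of quasi-compact open subsets. This definition involves no choice of a point of $D'$.

Let $y$ be a leg. Let $\Sh_y^\circ\subset\Sh_y$ be the open locus where $s_1(y)\neq0$. On its complement, $s_1=t_yi$ with $(i,s_2)\colon\sO(1)\oplus\sO\cong\mathcal E_a$. So the complement is the space $\Ig_S$ of such triples $(a,i,s_2)$, which does not depend on $y$. An element $\gamma\in B(1)$ acts on it by $s_2\mapsto s_2+\gamma i$, and $n\in N$ acts as $\gamma=nt_y$.

Let $\mathcal L_x$ be the sheaf on $\Sh_y/N_j$ of $\A_k$-valued $\psi_x$-eigenfunctions. Using traces as transition maps, put
\[\sI^b(y,x)=\varinjlim_jH^b(\Ig_S/N_j,\mathcal L_x).\]

\begin{proposition}\label{recursion}
There is a Hecke-equivariant almost exact sequence
\[\sI^0(y,x)\to\sW(y+D)\xrightarrow{\ \varepsilon_y\ }\rho_y\otimes_R\sJ(D)\xrightarrow{\ \partial\ }\sI^1(y,x).\]
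It is functorial in $S$ and depends only on the divisors $y$ and $D$. Here $\rho_y$ is the pullback along $y$ of the local system $\rho$ on $\Div^1$.
\end{proposition}

\begin{proof}
The map $\Sh_y^\circ\to Y_{y+D}$ sending $(a,s_1,s_2)$ to $(a,s_1,x\,s_1\wedge s_2)$ is an $N$-torsor, because $R\Gamma(X_S,\sO)=\underline K$ as a v-sheaf. The section $\beta=xs_2$ identifies $\mathcal L$ with $\mathcal L_x$. Replacing $x$ by $cx$ amounts to replacing $s_2$ by $c^{-1}s_2$, as in \eqref{J}.

Write $s_2(y)=\zeta s_1(y)$ on $\Sh_y^\circ$, so that $N$ translates $\zeta$. Let $j_r$ be the inclusion of the quasi-compact open set $\Sh_{y,r}=\{|\zeta|\leq|p|^{-r}\}$. The quotients $\Sh_{y,r}/N_r$ are open in $Y_{y+D}$ and exhaust it, and the closure of each lies in the next. The map $\Sh_{y,r+1}/N_r\to\Sh_{y,r+1}/N_{r+1}$ is finite \'etale. Therefore
\[\sW(y+D)=\varinjlim_rH^1(\Sh_y/N_r,j_{r!}\mathcal L_x)=\varinjlim_n\varinjlim_{r\geq n}H^1(\Sh_y/N_n,j_{r!}\mathcal L_x).\]
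As $\Sh_y/N_n$ is spatial, the inner colimit is the cohomology of the extension by zero from $\Sh^\circ_y/N_n$. The excision sequence now gives the proposition, with third term $\varinjlim_nH^1(\Sh_y/N_n,\mathcal L_x)$.

By the primitive comparison theorem \cite[Theorem 5.1]{Sch13}, flat base change to $S$ and (G1), we have $R\Gamma(\Sh_y,\A_k)=\widetilde H\otimes\A_k(S)[-1]$ almost. By Hochschild--Serre, \eqref{J} and (G4), the third term is $\rho_y\otimes_R\sJ(D)$.
\end{proof}

We regard all these functors as sheaves by evaluating them on strictly totally disconnected spaces. They commute with cofiltered limits of affinoids \cite[Proposition 14.9]{Sch17}, so almost isomorphisms can be tested at geometric points. For the same reason, let $\xi$ be a $C''$-point of $(\Spa C^\flat)^m_{C''}$, where $C''/C'$ is a complete algebraically closed extension. Then:

\begin{enumerate}
\item[(C)] An element of $\sJ$ or $\sW$ at $\xi$ extends to a neighbourhood of $\xi$, and a section of $M\otimes\A^+$ is constant near $\xi$. Both statements hold after multiplying by any $[\epsilon]$.
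\end{enumerate}

\begin{lemma}\label{igusa}
\begin{enumerate}
\item[(i)] If $y$ is disjoint from $D$, then $\sI^b(y,x)=0$ for all $b$, so $\varepsilon_y$ is an isomorphism.
\item[(ii)] We always have $\sI^0(y,x)=0$. Over $C'$, functionals are jointly injective on $\varprojlim_k\sI^1(y,x)$.
\item[(iii)] Let $0\neq x'\in B(d-1)(C')$, let $z$ be a leg over $C'$, and put $M=\sI^1(z,t_zx')$. The sheaf $y\mapsto\sI^1(y,t_yx')$ on $(\Spa C^\flat)_{C'}$ is $W_K$-equivariantly isomorphic to $M\otimes\A^+$, for an action of $W_K$ on $M$ through $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii) we may enlarge $C'$ and assume that $y$ and $x$ are defined over $C'$. By flat base change, the value of $\sI^b$ on $S$ is then $\sI^b\otimes\A_k(S)$.

(i) The group $B(1)\times(1+\sO^{\circ\circ})$ acts on this sheaf, the second factor by Teichm\"uller scalars. The elements $(nt_y,e(nx)^{-1})$ with $n\in N$ act trivially. Let $t_c$ be a non-zero section of $\sO(1)$ on the curve of $\Q_p$ vanishing at the image of $y$. Consider the homomorphism
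\[(\gamma,u)\longmapsto\Tr(\gamma xt_c/t_y)+t_c\log[u]\in\mathbb G.\]
It kills this copy of $N$, and it maps the second factor isomorphically onto the multiples of $t_c$. The induced map $B(1)/Nt_y=\mathbb A^1\to\mathbb A^1$ on quotients is multiplication by a unit times $x(y)$. So if $x(y)\neq0$, the action factors through $\mathbb G$, and it is trivial by Lemma \ref{trivial}. Then $[u]-1$ kills $\sI^b$ for all $u$, so $\sI^b$ is almost zero.

(ii) For the vanishing we may take $k=1$. Let $h$ be a $\psi_x$-eigenfunction of $N_j$ on $\Ig_{C'}$. Choose a closed polydisc $S\subset Z_{C'}$ around $x$ on which $\psi|_{N_j}$ is constant modulo $\varpi'$. Then $h$ is an eigenfunction over $S$. At the Gauss point of $S$ we have $x(y)\neq0$. By (i), the trace of $\epsilon h$ to $N_{j'}$ vanishes there for $j'$ large. Restriction of $\sO^+(S)$ to the Gauss point is isometric, hence remains almost injective after tensoring with any $\cO'$-module. So this trace almost vanishes over $S$, and in particular at $x$.

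Let $\sI^\bullet$ be the derived limit over $k$ of the complexes computing the $\sI^b$. Its reduction modulo $(\varpi,[\varpi'])$ lies in degrees $\geq1$. Hence $H^1(\sI^\bullet)=\varprojlim\sI^1$ is $\varpi$-torsion free and complete. Its reduction embeds in $H^1(\sI^\bullet/\varpi)$, which is torsion free and complete over $\cO'$. Apply Lemma \ref{functionals}.

(iii) Twist the action of $B(1)$ on functions on $\Ig_S$ by $\gamma\mapsto[e(\gamma x')]^{-1}$. For any leg $y$, the twisted action on $\sI^b(y,t_yx')$ factors through $B(1)/Nt_y=\mathbb A^1$. This is a quotient of $\mathbb G$, so the action is trivial by Lemma \ref{trivial}, applied at geometric points.

Now let $N\times N$ act through $(n,n')\mapsto nt_y+n't_z$. For a trivial torsion module $A$, the colimit of $H^a(N_j,A)$ under traces is zero for $a\neq d$ and is isomorphic to $A$ for $a=d$. The two Hochschild--Serre spectral sequences therefore identify both $\sI^1(y,t_yx')$ and $M\otimes\A_k(S)$ with the colimit of the twisted groups $H^{d+1}([\Ig_S/N_j\times N_j],\A_k)$.

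An element $g\in W_K$ multiplies $t_y$ and $x$ by $\chi(g)$. The resulting identification rescales $(i,s_2)$ by a scalar and reparametrizes the first copy of $N$. Both operations act on $M$ by automorphisms depending only on $\chi(g)$.
\end{proof}

\subsection{Main result}

For a geometric point $y$ of $(\Div^1)^m$, let $\Stab(y)\subset S_m$ be its stabilizer. It acts on $\rho^{\otimes m}$ by permuting the factors. We view $\Sym^2\rho$ as the module of symmetric tensors in $\rho^{\otimes2}$.

\begin{theorem}\label{structure}
Let $z$ be a sum of $d$ distinct points of $\Div^1(C')$. There are an $R$-linear direct summand $\fM$ of $\sJ(z)$ and an $R$-linear, $S_d$-equivariant morphism
\[\Theta\colon\sJ(y_1+\dots+y_d)\longrightarrow\rho^{\otimes d}\otimes_R\fM\otimes\A^+\]
on $(\Div^1)^d_{C'}$, both compatible in $k$, with the following property. At every geometric point $y$, the map $\Theta$ is an almost isomorphism onto the $\Stab(y)$-invariants.
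\end{theorem}

\begin{proof}
\emph{Step 1: exchanging points.}
Write $z=\sum z_i$ and $U=\Div^1_{C'}\smallsetminus\{z_1,\dots,z_d\}$. If $z_i$ is disjoint from $y_i+D''$, where $\deg D''=d-1$, then Lemma \ref{igusa}(i) gives a map
\[\varepsilon_{y_i}\varepsilon_{z_i}^{-1}\colon\rho_{z_i}\otimes\sJ(y_i+D'')\to\rho_{y_i}\otimes\sJ(z_i+D'').\]
It is an isomorphism if moreover $y_i$ is disjoint from $D''$. It is a Hecke-equivariant map of discrete $\mathbb T$-modules, hence is $R$-linear. Composing $d$ such maps, we obtain over $U^d$ a morphism
\[\mathsf E\colon\rho_z^{\otimes d}\otimes\sJ(y_1+\dots+y_d)\to\rho^{\otimes d}\otimes\sJ(z)\otimes\A^+.\]
Here $\rho_z^{\otimes d}=\bigotimes\rho_{z_i}$ is a constant free $R$-module. The map $\mathsf E$ is an isomorphism where the $y_i$ are distinct.

\emph{Step 2: producing period maps.}
Let $\lambda$ be a functional on $\widehat\sJ(z)=\varprojlim_k\sJ(z)$. As $\sJ(z)$ is discrete over $R$, the rule $m\mapsto(c\mapsto\lambda(cm))$ is an $R$-linear map $\widetilde\lambda\colon\sJ(z)\to R^*\otimes\A_k(C')$. Take $b\in\rho_z^{\otimes d}$ and an $\cO$-linear map $\ell\colon\A'/[\varpi']^j\to\cO$ for some $j$.

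By Lemma \ref{extension}(i), for $s\in\bT$ the section $[\epsilon]\widetilde\lambda\mathsf E(b\otimes s)$ is a series with coefficients in $\bV\otimes\A_k(C')$. Applying $\ell$ to the coefficients and passing to the limit over $k$ gives a period map. If all these period maps vanish, then $\lambda=0$, because $\mathsf E$ is an isomorphism at some point. Proposition \ref{density} therefore implies the following statement, for any $C'$ and $z$.

\begin{enumerate}
\item[(D)] Let $\fn$ be a generic ideal and $M$ a module on which functionals are jointly injective. Then every linear map $\widehat\sJ(z)\to M$ that kills $\fn\widehat\sJ(z)$ is zero.
\end{enumerate}

\emph{Step 3: rigidity.}
Let $M$ and $M'$ be $R$-linear summands of modules of the form $\sJ(z)$. Consider a compatible system of $R$-linear morphisms
\[\rho^{\otimes m}\otimes M\otimes\A^+\to\rho^{\otimes m}\otimes M'\otimes\A^+\]
on the open subset of $(\Div^1)^m_{C'}$ where the points are distinct and avoid a finite set. We claim that it equals $1\otimes\beta\otimes1$ for some $\beta\colon M\to M'$.

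Each element of $\rho^{\otimes m}\otimes M$ is fixed by a power of $\Phi$ in each variable. By Lemma \ref{extension}(ii), the morphism is constant in each variable when the others are fixed at a geometric point. Any two points are joined by a chain of changes of one variable, so the morphism is constant. It commutes with $W_K^m$. By \eqref{generic}, its commutators with $\End_R(\rho^{\otimes m})$ are killed by a generic ideal. They vanish by (D) and Lemma \ref{functionals}, which proves the claim.

\emph{Step 4: definition of $\Theta$.}
Let $b$ belong to a basis of $\rho_z^{\otimes d}$. By Step 3, $\mathsf E$ carries the projector onto $Rb$ to an idempotent of $\sJ(z)$. Let $\fM$ be its image, and let $\Theta$ be the $\fM$-component of $\mathsf E(b\otimes-)$. By Lemma \ref{extension}(i), the sections $\Theta(s)$, $s\in\bT$, extend uniquely from $U^d$ to $(\Div^1)^d_{C'}$. Hence so does $\Theta$.

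By Step 3, another choice of $z$ changes $\Theta$ only by an isomorphism of $\fM$. So $\Theta$ is an isomorphism wherever the $y_i$ are distinct.

\emph{Step 5: $\partial$ kills symmetric tensors.}
Fix a divisor $D''$ of degree $d-1$ over an extension of $C'$. We may take this extension spherically complete and rename it $C'$. Put $M''=(\rho^{\otimes(d-1)})^{\Stab(D'')}\otimes\fM$, a finite sum of copies of $\fM$. Suppose that $\Theta$ identifies $\sJ(u+D'')$ with $\rho\otimes M''$ at all geometric points $u\notin D''$. We claim that at these points the map
\[\partial\colon\rho_u\otimes\sJ(u+D'')\to\sI^1\]
kills $\Sym^2\rho\otimes M''$.

By Lemma \ref{igusa}(iii), $\partial$ is a $W_K$-equivariant map $\rho^{\otimes2}\otimes M''\otimes\A^+\to M\otimes\A^+$ in the variable $u$. By Lemma \ref{extension}(ii) it is constant. As $W'$ acts trivially on $M$, the restriction of $\partial$ to $\Sym^2\rho\otimes M''$ factors through $(\Sym^2\rho)_{W'}\otimes M''$. It vanishes by \eqref{generic}, (D) and Lemma \ref{igusa}(ii).

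\emph{Step 6: symmetry.}
On $(\Div^1)^{d+1}_{C'}$ consider
\[\Theta_0=(1\otimes\Theta)\varepsilon_{y_0}\colon\sW(y_0+\dots+y_d)\to\rho^{\otimes(d+1)}\otimes\fM\otimes\A^+.\]
It is an isomorphism where the $y_i$ are distinct. The group $S_{d+1}$ acts on both sheaves, and stabilizers act trivially on the stalks of $\sW$. By Step 3, the conjugate of $\Theta_0$ by $\sigma$ is $(1\otimes\iota_\sigma)\Theta_0$, for an action $\iota$ of $S_{d+1}$ on $\fM$. By (C), this identity holds at all points.

Take a point where $y_0=y_1$ is the only coincidence. By Step 5 and Proposition \ref{recursion}, the image of $\Theta_0$ contains $\Sym^2\rho\otimes\rho^{\otimes(d-1)}\otimes\fM$. On the image, $1\otimes\iota_{(01)}$ agrees with the exchange of the first two factors. Hence $\iota_{(01)}=1$, and so $\iota$ is trivial. Thus $\Theta_0$ is $S_{d+1}$-equivariant and $\Theta$ is $S_d$-equivariant.

\emph{Step 7: multiple points.}
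We argue by descending induction on the number of distinct points of $D=\sum y_i$. The initial case is Step 4. Let $y$ be a multiple point of $D$, and choose $z'\notin D$. Put $D'=D-y+z'$ and $D''=D'-y$. By Lemma \ref{igusa},
\[\rho_{z'}\otimes\sJ(D)\cong\sW(z'+D)=\sW(y+D')\cong\ker\bigl(\partial\colon\rho_y\otimes\sJ(D')\to\sI^1\bigr).\]
By Step 6 these isomorphisms are compatible with $\Theta$. The theorem holds at $D'$ by induction. So $\Theta_0$ embeds $\sW(y+D')$ in the $\Stab(y+D')$-invariants, and it remains to prove surjectivity.

Let $a$ be an invariant element. It lies in $\Sym^2\rho\otimes M''$, and it is the image of some $\widetilde a\in\rho_y\otimes\sJ(D')$. By (C), $\widetilde a$ extends to a section of $\rho_u\otimes\sJ(u+D'')$ for $u$ near $y$, with constant image $a$. By induction, Step 5 applies to $D''$. So $\partial\widetilde a$ vanishes for $u\neq y$ near $y$. By Lemma \ref{igusa}(iii) and (C), $\partial\widetilde a$ is constant near $y$, so it vanishes at $y$ too. Hence $a$ comes from $\sW(y+D')$.
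\end{proof}

\section{Breuil's lattice conjecture}

\subsection{Period maps modulo $\varpi$}

\begin{proposition}\label{faithful}
Assume $p>d$. Let $h\in\ov H$ be such that $N$ fixes $\ov\kappa_f(h)$ for every symmetric period map $f$. Then $N$ fixes $h$.
\end{proposition}

\begin{proof}
Take $k=1$. Put $\cO'_1=\cO'/\varpi'$ and $V=\rho^{\otimes d}\otimes_R\fM$. We now work with spaces over $\F$, and we neglect modules killed by $I\fa$. By Lemma \ref{extension}(i), $\Theta$ gives a $\Lambda_\infty\otimes\cO_1'$-linear map $\ov\bT\otimes_\F\cO'_1\to H^0(\cS,V\hot_\F\sO^+)^\cG$. Applying $R\Gamma_{\mathfrak j}[d]$, we get
\begin{equation}\label{inversion}
\ov H\otimes\cO'_1\to R\Gamma(Z,\ov\bT\otimes_{\Lambda_\infty}\sO/\sO^+)\otimes\cO'_1[d-1]\to R\Gamma([\cS/\cG],V\otimes_\F\sO/\sO^+)[d-1].
\end{equation}
We claim that both arrows are isomorphisms.

For the first, cover $Z$ by the affinoids $\{|Y_j|\leq|Y_i|\text{ for all }j\}$. The \v Cech complex of $\sO^+$ is the completed perfection of that of the blow-up of $\operatorname{Spec}\ov\Lambda$ at its closed point. So $R\Gamma(Z,\sO^+)$ is the completion of $\ov\Lambda_\infty$, up to negligible modules. Now apply $R\Gamma_{\mathfrak j}$ and use \eqref{counit}.

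The second arrow can be tested at geometric points of $Z$. Lift such a point to $y\in\widetilde Z(C_y)$. The fibre of $[\cS/\cG]$ is the classifying stack of $\Stab(y)$, which has order prime to $p$. Put $B=\cO_{C_y}\otimes_\F\cO'_1$, and consider the map of $B$-modules
\[\alpha\colon(\ov\bT\otimes_{\Lambda_\infty}\cO_{C_y})\otimes_\F\cO'_1\longrightarrow V^{\Stab(y)}\hot_\F\cO_{C_y}.\]
Both sides are flat modules or completions of such. We must show that $\alpha\otimes C_y/\cO_{C_y}$ is an isomorphism.

By Theorem \ref{structure}, $\alpha\otimes_B\sO^+/\varpi'$ is an almost isomorphism of sheaves on $\Spa C_y\times\Spa C'$. The sheaf $\sO^+/\varpi'$ is the kernel of $\varpi'$ on $\sO/\sO^+$. So Lemma \ref{compact}, with $m=2$, shows that its compactly supported cohomology is $(C_y/\cO_{C_y})\otimes_\F\cO_1'[-1]$, up to the modules we neglect. The projection formula proves the claim.

By Proposition \ref{vanishing}, $H^0$ of the last term of \eqref{inversion} is $H^0K(V)^\cG$. Hence the kernel of $\ov H\otimes\cO'_1\to H^0K(V)$ is killed by $I\fa$.

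The image of $h\otimes\epsilon$ comes from a class in $H^0K(\rho^{\otimes d}\otimes M_0)$, for some $R$-submodule $M_0\subset\fM$ of finite length. As in Step 2 above, the maps $\ell\circ[\epsilon]\widetilde\lambda\Theta$ are period maps, and they are symmetric by Theorem \ref{structure}. By Lemma \ref{functionals}, the common kernel $M_{00}\subset M_0$ of the maps $\ell\widetilde\lambda\colon M_0\to\ov{R^*}$ is killed by $\fa$. Finitely many of these maps embed $M_0/M_{00}$ in a power of $\ov{R^*}$.

By the hypothesis on $h$ and the left exactness in Proposition \ref{vanishing}, $I$ kills the image of our class in $H^0K(\rho^{\otimes d}\otimes M_0/M_{00})$. So $I\fa$ kills the image of $h\otimes\epsilon$ in $H^0K(V)$, and therefore kills $h\otimes\epsilon$. Thus $Ih=0$.
\end{proof}

\subsection{The lattice}

\begin{lemma}\label{ihara}
If $\ov\rho^{\,\mathrm{ss}}$ is not a twist of $1\oplus\omega$, then $\ov H^{\SL_2(K)}=0$.
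\end{lemma}

\begin{proof}
Otherwise, by admissibility, $\ov H$ contains a character $\eta\circ\det$. By (G2) and the Deligne--Serre lifting lemma, there is an eigenform in $H$ with $V_\lambda$ trivial and with $\pi$ unramified after twisting by the Teichm\"uller lift of $\eta^{-1}$. Its two Hecke eigenvalues are then congruent to $q+1$ and $1$. So its local Galois representation is a twist of an ordinary Barsotti--Tate representation whose Frobenius eigenvalues $\alpha,\beta$ satisfy $\alpha\equiv\beta/q\equiv1$. The semisimplified reduction of such a representation is $1\oplus\omega$.
\end{proof}

\begin{theorem}\label{main}
In the setting of \S\ref{setup}, assume $p>\max(2,d)$ and $\ov H^{\SL_2(K)}=0$. Let $r$ correspond to a map $\mathbb T\to\cO$, and let $\Pi$ be as in (G3). Let $\mathsf M\neq0$ be a finite-dimensional $E$-vector space, and suppose that $\Pi\otimes\mathsf M$ is embedded $G$-equivariantly in the $r$-eigenspace of $H[1/p]$. Then there is a lattice $\mathsf M^\circ\subset\mathsf M$ such that
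\[(\Pi\otimes\mathsf M)\cap H=L(r_w)\otimes_\cO\mathsf M^\circ.\]
\end{theorem}

\begin{proof}
Let $\fp\subset R$ correspond to $r_w$, and put $\mathbf L=(\Pi\otimes\mathsf M)\cap H$. Let $f$ be a symmetric period map. By Theorem \ref{unique}, the restriction of $\kappa_f$ to $\Pi_c\otimes\mathsf M$ is $\kappa\otimes c_f$ for some $c_f\in\mathsf M^\vee$. Let $\mathsf C$ be the $\cO$-span of the $c_f$. We claim that
\begin{equation}\label{formula}
\mathbf L=\{v\in\Pi\otimes\mathsf M:\ (1\otimes c)v\in L(r_w)\ \text{ for all }c\in\mathsf C\}.
\end{equation}

The inclusion $\subset$ holds because $\kappa_f(H)\subset\cK$. If it were strict, there would be $v\in\mathbf L\smallsetminus\varpi\mathbf L$ with $\varpi^{-1}v$ in the right side. Then $\kappa_f(I^sgv)\subset\varpi\cK+\cK_{\mathrm{tors}}$ for all $f$ and all $g\in G$. Since $\cK_{\mathrm{tors}}$ is negligible, $N$ fixes every $\ov\kappa_f(g\ov v)$. By Proposition \ref{faithful}, $N$ fixes $g\ov v$ for all $g$. So $\SL_2(K)$ fixes $\ov v\neq0$, contrary to our assumption. This proves \eqref{formula}.

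The module $\mathbf L$ spans $\Pi\otimes\mathsf M$ and contains no line. By \eqref{formula}, $\mathsf C$ therefore spans $\mathsf M^\vee$, and $L(r_w)\neq\Pi$. If $\mathsf C$ contained a line $Ec$, then $L(r_w)$ would contain $E\cdot(1\otimes c)\mathbf L=\Pi$. So $\mathsf C$ is a lattice. Applying \eqref{formula} to a basis of $\mathsf C$ gives the theorem, with $\mathsf M^\circ$ the dual lattice.
\end{proof}

By (G3) and Definition \ref{lattice}, both $\Pi$ and $L(r_w)$ depend only on $r_w$. Theorem \ref{intro} is the case $\dim\mathsf M=1$, combined with Lemma \ref{ihara}.

\end{document}
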